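# Nonuniqueness for Voronoi and site percolation on nonamenable spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Poisson–Voronoi percolation of any intensity, on any nonamenable Riemannian manifold with a cocompact isometry group, has a phase with infinitely many unbounded clusters. On manifolds with a cocompact isometry group, $p_c=p_u$ holds exactly when the Cheeger constant vanishes. This answers a question of Bühler, Dembin, Radhakrishnan and Severo. The same proof gives $p_c<p_u$ for site percolation on every nonamenable quasi-transitive graph, which is the Benjamini–Schramm conjecture in its original form. In both models the transition is continuous and has mean-field exponents. The proof uses neither the BK inequality nor unimodularity.

## 1. Results

We treat two models together.

**(V)** $M$ is a connected, complete, noncompact Riemannian manifold whose isometry group $G$ acts cocompactly. The set $\eta$ of *nuclei* is a Poisson process of intensity $\lambda\,\mathrm{vol}$, with $\lambda>0$ arbitrary. This includes all noncompact homogeneous manifolds and all infinite regular covers of closed manifolds.

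**(S)** $M$ is an infinite, connected, locally finite, quasi-transitive simple graph with edges of length one. Here $G=\mathrm{Aut}(M)$, the set $\eta$ is the vertex set, and $\mathrm{vol}$ counts vertices.

Colour each nucleus independently, white with probability $p$ and black otherwise. Let $\eta^+$ and $\eta^-$ be the white and black nuclei, and let
$$W=\{z\in M: d(z,\eta^+)\le d(z,\eta^-)\}.$$
The *clusters* are the path components of $W$. Model (V) is Poisson–Voronoi percolation and model (S) is Bernoulli site percolation.

Fix $o\in M$, a vertex in case (S). Let $\mathcal C(x)$ be the cluster of $x$, empty if $x\notin W$. Put
$$\tau_p(x,y)=\mathbb P_p(y\in\mathcal C(x)),\qquad \theta(p)=\mathbb P_p(\mathcal C(o)\text{ is unbounded}).$$
Let $p_c$ and $p_u$ be the thresholds for existence and for uniqueness of an unbounded cluster. Call $M$ *nonamenable* if its Cheeger constant $h(M)$ is positive.

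**Theorem 1.** *In either model, suppose that $M$ is nonamenable. Then there is $q\in(p_c,1)$ such that the following hold.*

*(a) For every $p\in(p_c,q]$ there are almost surely infinitely many unbounded clusters. In particular $p_c<p_u$.*

*(b) The kernel $\tau_q$ is bounded on $L^2(\mathrm{vol})$, and $\tau_q(x,y)\le Ce^{-c\,d(x,y)}$.*

*(c) We have $\theta(p_c)=0$. As $\delta\downarrow0$ and $n\to\infty$,*
$$\mathbb E_{p_c-\delta}\,\mathrm{vol}\,\mathcal C(o)=\delta^{-1+o(1)},\qquad \theta(p_c+\delta)=\delta^{1+o(1)},\qquad \mathbb P_{p_c}(\mathrm{vol}\,\mathcal C(o)>n)=n^{-1/2+o(1)}.$$

**Corollary 2.** *In model (V), for every $\lambda>0$, we have $p_c=p_u$ if and only if $h(M)=0$. If $M$ is nonamenable, simply connected and one-ended, then $p_c<1/2$.*

The first statement answers Question 5 of [BDRS], which was posed for homogeneous manifolds. The second answers Question 3 of [BDRS] for the stated class.

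### Previous results

For Voronoi percolation, Benjamini and Schramm [BS01] proved $p_c<p_u$ on $\mathbb H^2$ using planarity. On $\mathbb H^d$, Li and Liu [LL] proved sharpness, and Irlbeck and Müller [IM] proved $\inf_\lambda p_u>0$ for $d\ge3$. To our knowledge, nonuniqueness at general intensity was open even on $\mathbb H^3$.

The gap $p_u-p_c$ can be arbitrarily small. It tends to zero on $\mathbb H^d$ as $\lambda\to\infty$ [BDRS]. It also tends to zero as $\lambda\to0$ on higher-rank symmetric spaces with property (T) [GR].

For graphs, Benjamini and Schramm [BS96, Conjecture 6] conjectured that $p_c<p_u$ whenever the graph is nonamenable and quasi-transitive. Their standing model is site percolation. The bond version was proved by Hutchcroft for hyperbolic and nonunimodular graphs [H19, H20a], by Choi and Seo for acylindrically hyperbolic groups [CS], and in general by OpenAI [OAI] in September 2026. The last paper also obtains the operator bound, and the mean-field laws up to constant factors. It uses the BK inequality and Hutchcroft's nonunimodular theorem.

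Bond percolation is site percolation on the line graph, so Theorem 1(a) contains the bond nonuniqueness theorem. The general site case and the Voronoi case are new. For Voronoi percolation the BK inequality is not available, in general, after averaging over the tessellation.

### The method

Let $\chi_p$ be the susceptibility. The main step is Theorem 10: as $p\uparrow p_c$, the operator with kernel $\tau_p$ has weak $(1,1)$ norm at most $\chi_p^{o(1)}$, although its $L^1$ norm is $\chi_p$.

Consider invariant kernels below $\tau_p$ whose $L^2$ norm is smaller than their mass by a factor $e^{-s}$. Their largest possible mass is about $e^{-a_ps}$. Nonamenability makes $a_p$ finite, and $a_p$ is monotone, so it has a limit at $p_c$. Hence a fixed subcritical parameter $p'$ spreads mass almost as efficiently as any $p<p_c$.

Because $p'$-clusters are small, they can join two $p$-connections with very little overcounting. If the weak norm were a positive power of $\chi_p$, repeated joining would beat the optimal rate $a_p$.

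The operator viewpoint is due to Hutchcroft [H19]. The comparison of a kernel's mass with its norm is also central to [OAI], whose constructions are different and whose results we do not use. Section 3 combines the decision-tree methods of [OSSS, DRTa, DRTb, H20b] with exploration estimates in the spirit of [N, DM].

## 2. Preliminaries

Until Section 8, $M$ is nonamenable. Constants $c,C$ depend on the model and on their subscripts, and are uniform for $p$ in compact subsets of $(0,1)$. For a random variable, $\|Y\|_m$ is its $L^m(\mathbb P)$ norm. For an operator, $\|P\|$ is its $L^2$ norm.

### Geometry

Let $X=Go$. The group $G$ acts properly, so left Haar measure pushes forward to an invariant Radon measure $dx$ on $X$. Unspecified integrals are over $X$, and $|S|$ is the measure of $S\cap X$.

Let $V\ni o$ be a maximal subset of $X$ with mutual distances at least $2$. The *boxes*
$$Q_v=\{z\in M:d(z,v)=d(z,V)\},\qquad v\in V,$$
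are closed and cover $M$ with bounded multiplicity. They satisfy $B(v,1)\subset Q_v\subset B(v,r_0)$ for a constant $r_0$, so $|Q_v|\asymp1$. We identify $v$ with its box. For $A\subset V$ write $Q_A=\bigcup_{v\in A}Q_v$ and $\phi(A)=\sum_{v\in A}\phi(v)$.

The intersection graph of the boxes has bounded degree and is quasi-isometric to $M$. It is nonamenable exactly when $M$ is [K]. Thus the number of boxes in a ball of radius $r$ lies between $ce^{cr}$ and $Ce^{Cr}$ for large $r$.

The Markov kernel $P_*(x,y)\propto\mathbf 1\{d(x,y)\le4r_0\}$ on $X$ satisfies $\|P_*\|<1$. Indeed, its Dirichlet form controls the variance in each box and the differences between averages over adjacent boxes. Cheeger's inequality on $V$ then gives $\langle f,(1-P_*)f\rangle\ge c\langle f,f\rangle$, and the kernel is symmetric and nonnegative.

Define
$$Tf(x)=\int\tau(x,y)f(y)\,dy,\qquad \mathsf T\phi(u)=\sum_{v\in V}\tau(u,v)\phi(v),\qquad \chi=\chi_p=\int\tau_p(o,y)\,dy.$$
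Every row and column integral of $T$ equals $\chi$.

### Monotonicity

We couple the parameters as follows. In (S), use independent uniform labels. In (V), take two independent Poisson processes of intensity $\lambda\,\mathrm{vol}$ with uniform labels. Let $\eta_p^+$ consist of the points of the first with label at most $p$, and $\eta_p^-$ of the points of the second with label greater than $p$. Then $W_p$ increases with $p$.

A quantity is *increasing* if adding white nuclei and removing black ones cannot decrease it. Harris's inequality holds for increasing quantities, even when they involve different parameters. In (V), apply [LP, Theorem 20.4] to each process in turn.

The expected number of Voronoi cells meeting $B(x,r)$ is at most $C_r$. In (V) this follows from the Mecke formula: if the cell of $z$ meets this ball, then $B(x,d(x,z)-2r)$ contains no nucleus. By Jensen's inequality, the ball is white with probability at least $p^{C_r}$. Harris's inequality now gives
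$$\tau_p(x,y)\ge p^{C(1+d(x,y))},\tag{1}$$
with $C$ independent of $p$. It also gives $\tau(x,z)\ge\tau(x,y)\tau(y,z)$, so
$$\tau(x',y)\le Ce^{Cd(x,x')}\tau(x,y).\tag{2}$$
The same comparison holds for $Tf$ and $\mathsf T\phi$ when $f,\phi\ge0$. In particular $\mathsf T1\asymp\chi\asymp\mathbb E\,\mathrm{vol}\,\mathcal C(o)$, and the norms of $\tau$ on $L^r(X)$, $\ell^r(V)$ and $L^r(\mathrm{vol})$ are comparable.

**Lemma 3.** *Let $S\subset V$ be an increasing random set. Let the variables $Y_u\ge0$ and the event $\mathcal E$ be decreasing. For integers $m\ge1$,*
$$\Big\|\mathbf 1_{\mathcal E}\sum_{u\in S}Y_u\Big\|_m\le\mathbb P(\mathcal E)^{1/(2m)}\Big\|\sum_{u\in S}\|Y_u\|_{2m}\Big\|_m .$$

*Proof.* Expand the $m$th power. By Harris and Hölder, the term indexed by $u_1,\dots,u_m$ is at most $\mathbb P(\mathcal E)^{1/2}\prod_i\|Y_{u_i}\|_{2m}\,\mathbb P(u_1,\dots,u_m\in S)$. ∎

### Explorations

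Assign each nucleus to a box containing it, by a fixed rule. Let $\omega_v$ record the coloured nuclei assigned to $v$. These variables are independent.

An *exploration* reveals $\omega_{v_1},\omega_{v_2},\dots$, choosing each new box, or stopping, according to the previous answers. Let $\omega^{(i)}$ be $\omega$ with the first $i$ revealed variables replaced by those of an independent copy. We use the following fact.

**(R)** Given the first $i$ answers, $\omega^{(i)}$ has the original law of $\omega$. The same holds when $i$ is the finite random time at which the exploration stops.

Put
$$R_u=d(u,\eta^+)+3r_0,\qquad N(u)=\{v\in V:d(u,v)\le R_u\},\qquad N(A)=\bigcup_{u\in A}N(u).$$
Both $R_u$ and $N(u)$ are decreasing. To *examine* $u$ means to reveal the remaining boxes of $N(u)$ in order of distance from $u$. The answers tell us when to stop. They determine $N(u)$ and the nearest nuclei of every point of $Q_u$, and hence $W\cap Q_u$.

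Exponential growth gives
$$\mathbb P(d(x,\eta^\pm)\ge r)\le C\exp(-ce^{cr}).\tag{3}$$
Thus $\mathbb P(v\in N(u))\le J(u,v):=C\exp(-ce^{c\,d(u,v)})$. Summing over annuli gives
$$\sum_vJ(u,v)^{1/m}e^{b\,d(u,v)}\le C_bm^{C_b}\qquad(m\ge1,\ b\ge0).\tag{4}$$

Suppose we are given finitely many starting boxes and a class of paths starting in them. Suppose the class is closed under taking initial segments, and that membership is determined by examining boxes covering the path. We explore the class by examining the starting boxes, and then repeatedly examining a box met by a path of the class that lies within the boxes already examined.

When this stops, the examined set $E$ consists of the starting boxes and all boxes met by paths of the class. To see this, stop any such path when it first meets an unexamined box. The revealed set is $N(E)$.

### Wired clusters

Let $L(v)$ consist of $v$ and all boxes met by white paths starting in $Q_v$. This set is increasing, and the relation $u\in L(v)$ is symmetric. Making the relevant balls white and using Harris gives
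$$\mathbb P(u\in L(v))\le C\tau(u,v),\qquad \mathbb P(\mathcal C(z)\cap Q_v\ne\emptyset)\le C\tau(z,v).\tag{5}$$

For finite $A\subset V$, put $Z_A=\{z:d(z,Q_A)\le d(z,\eta^-)\}$. Then $W\cup Z_A$ is the white set obtained by filling $Q_A$ with white nuclei. The *wired cluster* $K(A)$ is the set of boxes met by paths in $W\cup Z_A$ starting in $Q_A$. Exploring $K(v)$ reveals the set
$$D(v)=N(K(v)).$$

**Lemma 4.**

*(a) $K(A)=\bigcup_{v\in A}K(v)$, and $K(A)$ does not depend on $(\omega_v)_{v\in A}$.*

*(b) Suppose an exploration stops with revealed set $S$. Given its answers, $K(A\cup S)$ has the law it would have if $S$ were deterministic.*

*(c) $L(v)\subset K(v)\subset\bigcup_{u:\,v\in N(u)}L(u)$.*

*Proof.* (a) We have $Z_A=\bigcup_{v\in A}Z_v$, and a shortest path from a point of $Z_v$ to $Q_v$ stays in $Z_v$. Cutting a path at its last visit to $Z_A$ gives the first claim. Black nuclei in $Q_A$ do not affect $Z_A$. Outside $Z_A$, some black nucleus is strictly closer than $Q_A$, so nuclei in $Q_A$ do not affect the colour.

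(b) This follows from (a) and (R).

(c) The first inclusion is clear. Take a path in $W\cup Z_v$ from $Q_v$ to $Q_y$. If it is white, take $u=v$. Otherwise let $z$ be its position at the supremum of its nonwhite times. By continuity, $d(z,Q_v)\le d(z,\eta^+)$. Choose a box $u$ containing $z$, with $u=y$ if that time is the final time. Then $y\in L(u)$ and $d(u,v)\le R_u$. ∎

## 3. Sharpness and tree-graph bounds

The next proposition recovers, without BK, the bounds of Aizenman and Newman [AN] that we need.

**Proposition 5.** *We have $0<p_c<1$, and $\theta(p)\ge c(p-p_c)$ for $p>p_c$. For $p<p_c$ we have $\chi_p<\infty$. Moreover, for such $p$, all $x\in V$, all bounded $\phi\ge0$ and all integers $m\ge1$,*
$$\mathbb E\,\phi(D(x))\le C\,\mathsf T\phi(x),\tag{6}$$
$$\mathbb E[\phi(D(x))^2]\le C\,\mathsf T[(\mathsf T\phi)^2](x),\tag{7}$$
$$\|\#D(x)\|_m\le Cm^C\chi^2.\tag{8}$$

In particular, (8) also bounds $\#L(x)$, $|\mathcal C(z)|$ and $\mathrm{vol}\,\mathcal C(z)$, for every $z\in M$.

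*Proof.* **Influences.** Let
$$\xi_v=\sum_{z\text{ assigned to }v}\frac{\mathbf 1\{z\text{ white}\}-p}{p(1-p)} .$$
Then $\mathbb E\xi_v=0$ and $\|\xi_v\|_m\le Cm$. For an increasing indicator $f$, the quantity $\mathbb E[f\xi_v]$ is the expected number of nuclei assigned to $v$ whose colour is pivotal. Let $\mathrm{Inf}_v(f)$ be the probability that resampling $\omega_v$ changes $f$. We claim that
$$\mathrm{Inf}_v(f)\le2\,\mathbb E[f\xi_v].\tag{9}$$
In (S), resample one vertex at a time. In (V), remove the old nuclei and insert the new ones at independent uniform times. The configuration has the same law at every time. By the Mecke formula, the expected number of changes of $f$ is at most
$$2\lambda\int_{Q_v}\mathbb E\big[f(\omega+z^{\rm white})-f(\omega+z^{\rm black})\big]\,d\mathrm{vol}(z)=2\,\mathbb E[f\xi_v].$$

If $g$ is an indicator determined by an exploration that stops at a finite time $n$, then (R) gives the OSSS inequality
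$$\mathrm{Cov}(f,g)=\mathbb E\big[g(\omega)(f(\omega)-f(\omega^{(n)}))\big]\le\sum_v\mathbb P(v\text{ is revealed})\,\mathrm{Inf}_v(f).$$
The inequality follows by telescoping over the configurations $\omega^{(i)}$.

Fix a finite set $\Lambda\ni x$. Define $L^\Lambda$ like $L$, using only paths in $Q_\Lambda$. Put $Y=\phi(L^\Lambda(x))$, which is bounded, and $f=\mathbf 1\{Y\ge t\}$.

Mark each box $u$ that meets $Q_\Lambda$ independently with probability $1-e^{-\phi(u)/t}$. Explore the white paths in $Q_\Lambda$ from the marked boxes. A box $u$ is examined exactly when $L^\Lambda(u)$ contains a mark. Let $g$ indicate that $x$ is examined.

Averaged over the marks, the covariance is
$$\mathrm{Cov}(f,1-e^{-Y/t})\ge\Big(\tfrac12-t^{-1}\mathbb E[Y\wedge t]\Big)\mathbb P(Y\ge t).$$
By Harris, $v$ is revealed with probability at most $t^{-1}\sum_uJ(u,v)\,\mathbb E[\phi(L(u))\wedge t]$. Therefore
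$$\Big(\frac t2-\mathbb E[Y\wedge t]\Big)\mathbb P(Y\ge t)\le2\sum_v\mathbb E[f\xi_v]\sum_uJ(u,v)\,\mathbb E[\phi(L(u))\wedge t].\tag{10}$$

**Sharpness.** Let $f_n(p)=\mathbb P_p(\#L(o)\ge n)$. This event depends only on the colouring of a bounded region, so Russo's formula applies. We also have
$$\mathbb E[\#L(u)\wedge n]\le C\,\mathbb E[\#L(o)\wedge n].$$
Indeed, by Harris we may require $B(u,r_0)$ to be white, and an isometry changes the number of boxes met by a set by at most a constant factor.

Apply (10) with $\phi=1$, $x=o$, $t=n$ and $\Lambda$ large. This gives
$$f_n'\ge\Big(\frac{cn}{\sum_{0\le i<n}f_i}-C\Big)f_n .$$
For suitable constants, $g_n=C'e^{Cp}f_n$ therefore satisfies $g_n'\ge ng_n/\sum_{i<n}g_i$.

Lemma 3.1 of [DRTa] applies to any uniformly bounded, convergent sequence of increasing differentiable functions satisfying this inequality on an interval. It gives a point $\tilde p$ such that $g_n(p)$ decays exponentially for $p<\tilde p$, and $\lim_n g_n(p)\ge p-\tilde p$ for $p>\tilde p$. Since $\lim_nf_n\asymp\theta$, the claims about $\chi$ and $\theta$ follow.

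By (1) and exponential growth, $\chi_p=\infty$ for $p$ near $1$, so $p_c<1$. The bound $p_c>0$ is elementary in (S). In (V) it is [BDRS, Theorem C.1], which requires only bounded curvature, positive injectivity radius and superlinear growth.

**Moments.** Let $p<p_c$. Let $S=N(L^\Lambda(x))$ be the set revealed when exploring $L^\Lambda(x)$, and put
$$\Xi=\sum_{v\in S}\mathsf T\phi(v)\,\xi_v .$$
This is the terminal value of a martingale, and it does not depend on $t$. Since the exploration determines $f$, we have $\mathbb E[f\xi_v\mathbf 1\{v\notin S\}]=0$. Hence (10), together with (2), (4) and (5), gives
$$t\,\mathbb P(Y\ge t)\le C\,\mathbb E\big[(\mathsf T\phi(x)+|\Xi|)\mathbf 1\{Y\ge t\}\big]\qquad(t>0).$$
Multiply by $t^{m-2}$, integrate, and use Hölder. For $m\ge2$ we obtain
$$\|Y\|_m\le C\big(\mathsf T\phi(x)+\|\Xi\|_m\big).\tag{11}$$

Harris gives $\mathbb P(v\in S)\le C\sum_u\tau(x,u)J(u,v)\le C\tau(x,v)$. Orthogonality of martingale increments and (11) then give $\mathbb EY^2\le C\,\mathsf T[(\mathsf T\phi)^2](x)$.

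Next take $\phi=1$. The Burkholder–Rosenthal inequality [Hi] bounds the $L^r$ norm of a martingale, for $r\ge2$, by $Cr$ times the sum of the $L^r$ norms of its predictable square function and its largest increment. Thus
$$\|\Xi\|_{2m}\le Cm\chi\Big(\|\#S\|_m^{1/2}+m(\mathbb E\,\#S)^{1/(2m)}\Big)\le Cm^2\chi\,\|\#S\|_m^{1/2}.$$
Lemma 3 and (4) give $\|\#S\|_m\le Cm^C\|Y\|_m$. So (11) yields $\|Y\|_m\le Cm^C\chi\|Y\|_m^{1/2}$, and hence $\|Y\|_m\le Cm^C\chi^2$.

Letting $\Lambda\uparrow V$ and recalling (5), we obtain (6)–(8) with $L$ in place of $D$. Finally, Lemmas 3 and 4(c) give
$$\|\phi(D(x))\|_m\le\sum_uJ(u,x)^{1/(2m)}\|\phi_m(L(u))\|_m,\qquad \phi_m(y)=\sum_vJ(y,v)^{1/(2m)}\phi(v).$$
By (2) and (4), this transfers all three bounds to $D$. ∎

For small $\delta>0$ we will use the parameters
$$p=p_c-\delta,\qquad q=p_c+\delta,\qquad k=\lfloor\delta^{-2}\rfloor.\tag{12}$$

**Lemma 6.** *Let $\varrho$ be the likelihood ratio of $\mathbb P_q$ with respect to $\mathbb P_p$ for the first $k$ steps of an exploration. Then $\mathbb E_p\varrho^m\le C_m$ for every $m\geq 1$. Moreover $\chi_{p_c-\delta}\ge\delta^{-1+o(1)}$.*

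*Proof.* For one nucleus, the $m$th moment of the likelihood ratio is
$$p(q/p)^m+(1-p)\big((1-q)/(1-p)\big)^m\le1+C_m\delta^2.$$
For one box it is therefore at most $e^{C_m\delta^2}$. Conditioning successively on the answers proves the first claim.

The event $\{\#D(o)>k\}$ is determined by the first $k$ answers. By Hölder, for $m\ge 2$,
$$c\delta\le\theta(q)\le\mathbb P_q(\#D(o)>k)\le C_m\,\mathbb P_p(\#D(o)>k)^{1-1/m}.\tag{13}$$
Take $m=2$ and use (8). This gives $c\delta^2\le C_n(\chi_p^2\delta^2)^n$ for every $n$, which proves the second claim. ∎

In particular $\chi_p\to\infty$ as $p\uparrow p_c$. From now on, subcritical parameters are close enough to $p_c$ that $\chi_p\ge3$.

## 4. Joining connections with little overcounting

The following is a reversed Simon–Lieb inequality; compare [AN, DP]. Fix $p'<p_c$ and let $p\in[p',p_c)$. Primed objects refer to $p'$ and unprimed objects to $p$.

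For a set $U\subset X$ of finite measure, put
$$\Lambda=\{v\in V:T\mathbf 1_U(v)\le\chi^{-4}\}.\tag{14}$$
These are the boxes from which $U$ is hard to reach. Let $\tau^\Lambda(z,w)$ be the probability that a path in $W\cap Q_\Lambda$ joins $z$ to $w$.

**Proposition 7.** *For every $\varepsilon>0$ and all $x,w\in X$,*
$$\int_U\!\int\tau(x,y)\,\tau'(y,z)\,\tau^\Lambda(z,w)\,dz\,dy\le\chi^\varepsilon\tau(x,w)+e(x,w),$$
*where $e\ge0$ and $\int e(x,w)\,dw\le C\chi^{-n}$ for every $n$. The constant depends on $p',\varepsilon,n$, but not on $p,U,x$.*

*Proof.* In this proof, constants may depend on $p'$ and $\varepsilon$. The variables $\omega_v$ record both parameters, and $R_u$ and $N(u)$ are defined using the $p'$-white nuclei. Examining $u$ then determines both $W'$ and $W$ on $Q_u$.

Put
$$\phi(v)=|U\cap Q_v|,\qquad \psi(v)=\min\{1,\sqrt{T\mathbf 1_U(v)}\}.$$
By (6), $\mathbb E\,\phi(K'(v))\le C\,T'\mathbf 1_U(v)\le C\psi(v)^2$. By (8), every moment of $\#D'(v)$ is bounded uniformly in $v$.

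**Step 1.** For every finite $A\subset V$ and every integer $m\ge0$,
$$\mathbb E[\phi(K'(A))^m]\le C_m(1+\psi(A))^m.\tag{15}$$
We use induction on $m$. We have
$$\phi(K'(A))^{m+1}\le\sum_{v\in A}\phi(K'(v))\,\phi\big(K'(A\cup D'(v))\big)^m .$$
In the term indexed by $v$, condition on the exploration of $K'(v)$. By Lemma 4(b) and the induction hypothesis, its expectation is at most
$$C_m(1+\psi(A))^m\,\mathbb E\big[\phi(K'(v))(1+\#D'(v))^m\big].$$
Since $\phi(K'(v))\le C\#D'(v)$, Cauchy–Schwarz bounds the last expectation by $C_m(\mathbb E\,\phi(K'(v)))^{1/2}\le C_m\psi(v)$. Summing over $v$ proves (15).

**Step 2.** Let $\Gamma(u)$ be the set of points reachable from $Q_u$ by a path that runs first in $W'$, then in $W\cap Q_\Lambda$, and then in $W'$. Any of the portions may be absent. We claim that
$$\big\|\,|\Gamma(u)\cap U|\,\big\|_m\le C_m.\tag{16}$$
Explore the paths consisting of the first two portions. The examined set $E$ lies in $L(u)$. Every box of $E\setminus L'(u)$ meets $Q_\Lambda$, and $\psi\le\chi^{-2}$ on $\Lambda$. By (2), the revealed set $S=N(E)$ satisfies
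$$\psi(S)\le\#D'(u)+C\chi^{-2}\sum_{y\in L(u)}e^{CR_y}.$$
Lemma 3, (3) and (8) give $\|\psi(S)\|_m\le C_m$. Every box meeting $\Gamma(u)$ belongs to $K'(S)$. So (16) follows from Lemma 4(b) and (15).

**Step 3.** Call $u$ *bad* if $|\Gamma(u)\cap U|>\chi^{\varepsilon/2}$, or if some $W'$-cluster $\mathcal C'$ meeting $Q_u$ has $|\mathcal C'|>\chi^{\varepsilon/2}$. Let $\mathcal B_v$ be the event that $v\in N(u)$ for some bad $u$. By (16), (8) at $p'$, and Markov's inequality,
$$\mathbb P(\mathcal B_v)\le\sum_uJ(u,v)^{1/2}\,\mathbb P(u\text{ is bad})^{1/2}\le C_n\chi^{-n}\quad\text{for every }n.$$

Let $\mathcal N(w)$ be the measure of the set of pairs $(y,z)\in U\times X$ such that $y$ is joined to $z$ in $W'$ and $z$ is joined to $w$ in $W\cap Q_\Lambda$. We claim that
$$\mathbb P\big(\mathcal N(w)>\chi^\varepsilon\text{ for some }w\in\mathcal C(x)\big)\le C_n\chi^{-n}.\tag{17}$$

Suppose there is such a $w$. Let $\Gamma$ be the union of the path component of $w$ in $W\cap Q_\Lambda$ and all $W'$-clusters meeting that component. Then $\Gamma\subset\mathcal C(x)$ and
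$$\mathcal N(w)\le\int_{\Gamma\cap U}|\mathcal C'(y)|\,dy.$$
So either $|\Gamma\cap U|>\chi^{\varepsilon/2}$, or $\Gamma$ contains a $W'$-cluster of measure greater than $\chi^{\varepsilon/2}$. In the second case, replace $\Gamma$ by that cluster.

In both cases every box $u$ meeting $\Gamma$ is bad. Let $\Sigma$ be the union of $N(u)$ over these boxes. In any configuration that agrees with $\omega$ on $\Sigma$, these boxes remain bad and have the same sets $N(u)$.

Now explore $L(x_0)$, where $x\in Q_{x_0}$. This reveals all of $\Sigma$. If $v_i$ is the first revealed box in $\Sigma$, then $\omega^{(i-1)}\in\mathcal B_{v_i}$. By (R) and a union bound over $i$, the probability in (17) is at most
$$\mathbb E[\#N(L(x_0))]\,\sup_v\mathbb P(\mathcal B_v)\le C\chi\sup_v\mathbb P(\mathcal B_v).$$
This proves (17).

**Step 4.** By Harris's inequality in the coupling, the integral in the proposition is at most $\mathbb E[\mathcal N(w);\,w\in\mathcal C(x)]$. Take
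$$e(x,w)=\mathbb E[\mathcal N(w);\,w\in\mathcal C(x),\ \mathcal N(w)>\chi^\varepsilon].$$
On this event $\mathcal N(w)\le|\mathcal C(x)|^2$. Hence $\int e(x,w)\,dw$ is at most the expectation of $|\mathcal C(x)|^3$ on the event in (17). Cauchy–Schwarz and (8) finish the proof. ∎

## 5. The weak-type estimate

In this section, a *kernel* is a $G$-invariant measurable function $P:X\times X\to[0,\infty)$ with $\int P(x,y)\,dy=1$. For integers $s\ge1$, define
$$F_p(s)=\sup\big\{m\ge0:\ mP\le\tau_p\text{ for some kernel }P\text{ with }\|P\|\le\tfrac12e^{-s}\big\}.$$
A power of $P_*$ of order $Cs$ has the required norm, bounded density, and range at most $Cs$. By (1),
$$e^{-C_0s}\le F_p(s)\le\chi_p.\tag{18}$$

We will use the following observation twice:
$$\|P\|\le\tfrac14e^{-s}\ \text{ and }\ \int\big(mP(x,y)-\tau(x,y)\big)_+\,dy\le\frac m2\quad\Longrightarrow\quad F(s)\ge\frac m2.\tag{19}$$
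Indeed, $\min(mP,\tau)$ has row integral at least $m/2$, and after normalisation it is at most $2P$.

**Lemma 8.** *For $p<p_c$, the limit $a_p=\lim_{s\to\infty}-\frac1s\log F_p(s)$ exists and lies in $[0,C_0]$. There is a constant $C_1$, independent of $p$, such that*
$$F_p(s)\le(s\chi_p)^{C_1}e^{-a_ps}.\tag{20}$$

*Proof.* Let $s=s_1+s_2$. Choose $m_iP_i\le\tau$ with $\|P_i\|\le\frac12e^{-s_i}$ and $m_i\ge F(s_i)/2$. By Harris,
$$m_1m_2(P_1P_2)(o,y)\le\mathbb E[|\mathcal C(o)|;\,y\in\mathcal C(o)].$$
Consequently, for any $\ell>0$,
$$\int\big(m_1m_2(P_1P_2)(o,y)-\ell\tau(o,y)\big)_+dy\le\mathbb E[|\mathcal C(o)|^2;\,|\mathcal C(o)|>\ell].$$
Take $n=\lceil C'(s+\log\chi)\rceil$ with $C'$ large, and let $\ell$ be $e$ times the bound on $\||\mathcal C(o)|\|_n$ supplied by (8). Then $\ell\le(s\chi)^C$. The right side above is at most $\ell^2e^{-n}$, which is at most $m_1m_2/2$ by (18). Thus (19) gives
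$$F(s_1+s_2)\ge(s\chi)^{-C}F(s_1)F(s_2).$$

So $f=-\log F$ is subadditive up to the increasing error $C\log(s\chi)$. The de Bruijn–Erdős lemma [dBE] says that $f(s)/s$ converges whenever such an error is summable against $s^{-2}$. Repeated doubling gives
$$a_ps\le f(s)+C\sum_{i\ge1}2^{-i}\log(2^is\chi),$$
which implies (20). ∎

Since $F_p$ increases with $p$, the rate $a_p$ decreases. Set
$$a=\lim_{p\uparrow p_c}a_p\in[0,C_0].$$

Define the weak $(1,1)$ norm
$$\mathcal A_p=\sup\Big\{t\,|\{T_pf>t\}|:\ t>0,\ f\ge0,\ \int f=1\Big\}\le\chi_p.$$
Marcinkiewicz interpolation with $\|T\|_{\infty\to\infty}=\chi$ bounds the norm of $T$ on $L^{1/(1-\varepsilon)}$ by $C_\varepsilon\mathcal A^{1-\varepsilon}\chi^\varepsilon$. By symmetry and Riesz–Thorin interpolation,
$$\|T\|_{2\to2},\ \|T\|_{4\to4}\le C_\varepsilon\mathcal A^{1-\varepsilon}\chi^\varepsilon\qquad(0<\varepsilon\le\tfrac14).\tag{21}$$

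**Lemma 9.** *For every $\gamma\in(0,1)$ and $B\ge1$, there is $B^+\geq 1$ such that the following holds for all $p<p_c$ sufficiently close to $p_c$. If $\mathcal A_p\ge\chi^\gamma$ and $1\le s\le B\log\chi$, then some integer $s^+\in[1,B^+\log\chi]$ satisfies*
$$e^{as^+}F_p(s^+)\ge\chi^{\gamma/2}\,e^{as}F_p(s).$$

*Proof.* **Choice of kernels.** Put $\varepsilon=\gamma/(8+4a)$, $B_1=2C_0B+10$ and $s_1=\lceil B_1\log\chi\rceil$. Fix $p'<p_c$ with $(a_{p'}-a)B_1<\varepsilon$. This choice does not depend on $p$.

Lemma 8 at $p'$, the divergence of $\chi$, and (18) show that for $p$ close to $p_c$ we can choose kernels $P_1,P_2$ with
$$m_1P_1\le\tau_{p'},\qquad \|P_1\|\le\tfrac12e^{-s_1},\qquad m_1\ge\chi^{-\varepsilon}e^{-as_1},$$
$$m_2P_2\le\tau_p,\qquad \|P_2\|\le\tfrac12e^{-s},\qquad m_2\ge\tfrac12F_p(s)\ge\tfrac12\chi^{-C_0B}.$$

Choose a probability density $f$ and $t>0$ such that $U=\{Tf>t\}$ satisfies $t|U|\ge\mathcal A/2$. Put $g=t\mathbf 1_U/Tf$. Then $g\le\mathbf 1_U$, and
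$$\int f(x)\tau(x,y)g(y)\,dx=t\mathbf 1_U(y).\tag{22}$$
Define $m_0(x)=Tg(x)$, so that $\int fm_0=t|U|$. Also define
$$\kappa(x,w)=m_1m_2\int\tau(x,y)g(y)(P_1P_2)(y,w)\,dy,$$
$$\Delta(x)=\int\big(\kappa(x,w)-\chi^\varepsilon\tau(x,w)\big)_+\,dw.$$
The row $\kappa(x,\cdot)$ has mass $m_0(x)m_1m_2$. We will find $x$ for which this mass is large and the excess $\Delta(x)$ is at most half of it.

**The excess is small.** Take $\Lambda$ as in (14), and let $\rho(z)=\int(\tau-\tau^\Lambda)(z,w)\,dw$. Write $m_2P_2\le\tau^\Lambda+(\tau-\tau^\Lambda)$. Apply Proposition 7 to the first term and (22) to the second. This gives
$$\int f\Delta\le C_n\chi^{-n}+m_1t\int_UP_1\rho.\tag{23}$$

Let $H=X\cap Q_{V\setminus\Lambda}$. By (2), $T\mathbf 1_U\ge c\chi^{-4}$ on $H$. Since $\int T\mathbf 1_U=\chi|U|$, we get $|H|\le C\chi^5|U|$.

A connection counted by $\rho(z)$ requires $\mathcal C(z)$ to meet a box outside $\Lambda$. By (5), this has probability at most $C\,T\mathbf 1_H(z)$. Cauchy–Schwarz and (8) therefore give $\rho\le C\chi^2(T\mathbf 1_H)^{1/2}$. By Jensen's inequality and $\|T\|\le\chi$,
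$$\frac1{|U|}\int_UP_1\rho\le C\chi^2\Big(\frac{\langle\mathbf 1_U,P_1T\mathbf 1_H\rangle}{|U|}\Big)^{1/2}\le C\chi^2\Big(e^{-s_1}\chi\sqrt{|H|/|U|}\Big)^{1/2}\le C\chi^4e^{-s_1/2}\le\frac{Cm_2}\chi .$$

The product $m_1m_2t|U|$ is bounded below by a fixed negative power of $\chi$. Taking $n$ large in (23), we conclude that for $p$ close to $p_c$,
$$\int f\Delta\le\tfrac18m_1m_2t|U|.$$
Hence $\int f\,\big(m_0-2\Delta/(m_1m_2)\big)\ge\frac38\mathcal A$. There is therefore a point $x$ with
$$m_0(x)\ge\mathcal A/4,\qquad \Delta(x)\le\tfrac12m_0(x)m_1m_2.$$

**The new kernel.** Average the probability density $\tau(x,\cdot)g/m_0(x)$ over the compact stabiliser of $x$. Let $P_0$ be the kernel having this average as its row at $x$. Then $m_0(x)P_0\le\tau$. By (21) and $\mathcal A\ge\chi^\gamma$, for $p$ close to $p_c$,
$$\|P_0\|\le4\|T\|/\mathcal A\le\chi^\varepsilon.$$
Set
$$P=P_0P_1P_2,\qquad m=\chi^{-\varepsilon}m_0(x)m_1m_2,\qquad s^+=s+s_1-\lceil\varepsilon\log\chi\rceil.$$
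Then $1\le s^+\le(B+B_1)\log\chi$ and $\|P\|\le\frac14e^{-s^+}$. The row $mP(x,\cdot)$ is the stabiliser average of $\chi^{-\varepsilon}\kappa(x,\cdot)$. By convexity,
$$\int\big(mP(x,w)-\tau(x,w)\big)_+\,dw\le\chi^{-\varepsilon}\Delta(x)\le m/2.$$
Now (19) gives $F(s^+)\ge m/2$, and so
$$e^{as^+}F(s^+)\ge c\,\chi^{\gamma-(2+a)\varepsilon}\,e^{as}F(s)=c\,\chi^{3\gamma/4}\,e^{as}F(s).$$
This proves the lemma when $\chi$ is large. ∎

**Theorem 10.** *As $p\uparrow p_c$, each of $\mathcal A_p$, $\|T_p\|_{2\to2}$ and $\|T_p\|_{4\to4}$ is at most $\chi_p^{o(1)}$.*

*Proof.* Suppose that $\mathcal A_p\ge\chi_p^\gamma$ along a sequence $p\uparrow p_c$, for some $\gamma\in(0,1)$. Fix an integer $j>2C_1/\gamma$. Apply Lemma 9 $j$ times, starting from $s=1$.

For $p$ far enough along the sequence, this gives $s\le B_*\log\chi$, with $B_*$ independent of $p$, such that $e^{as}F_p(s)\ge e^{-C_0}\chi^{j\gamma/2}$. On the other hand $a\le a_p$, so (20) gives
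$$e^{as}F_p(s)\le(B_*\chi\log\chi)^{C_1}.$$
These bounds are incompatible as $\chi\to\infty$. The operator bounds follow from (21). ∎

## 6. Critical behaviour: proof of Theorem 1(c)

Let $\tilde\chi=\sum_{y\in V}\tau(o,y)\asymp\chi$. Apply the definition of $\mathcal A$ to the uniform density on $X\cap Q_o$. With (2), this gives
$$\#\{y\in V:\tau(o,y)\ge t\}\le C\mathcal A/t.$$
Thus each set $\{y:e^{-j-1}<\tau(o,y)\le e^{-j}\}$ contributes at most $C'\mathcal A$ to $\tilde\chi$. At least half of $\tilde\chi$ therefore comes from indices $j\ge\lfloor\tilde\chi/(2C'\mathcal A)\rfloor$. By Theorem 10,
$$\sum_{y\in V}\tau(o,y)\log\frac1{\tau(o,y)}\ge\chi^{2-o(1)}.\tag{24}$$

We compare this sum with the derivative of $\tilde\chi$. Let $f_y=\mathbf 1\{y\in\mathcal C(o)\}$, and let $\pi_{y,v}$ be its conditional expectation given all boxes except $v$. Subadditivity of entropy for product measures [BLM, Theorem 4.10] gives
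$$\tau(o,y)\log\frac1{\tau(o,y)}\le\sum_v\mathbb E\Big[\pi_{y,v}\log\frac1{\pi_{y,v}}\Big].$$
(The countable version follows from the finite one by martingale convergence.) For $b\ge1$ and $\pi\in[0,1]$, splitting at $\pi=e^{-b}$ shows that
$$\pi\log(1/\pi)\le2b\,\pi(1-\pi)+e^{-b/2}\mathbf 1\{0<\pi<1\}.$$

For the first term, $2\mathbb E[\pi_{y,v}(1-\pi_{y,v})]=\mathrm{Inf}_v(f_y)\le2\mathbb E[f_y\xi_v]$ by (9). Raising $p$ in finitely many boxes and using monotonicity shows that $\sum_{y,v}\mathbb E[f_y\xi_v]\le d\tilde\chi/dp$ wherever this derivative exists.

For the second term, suppose $0<\pi_{y,v}<1$. Then some value of $\omega_v$ connects $o$ to $y$ and another does not. The connecting path must meet $Z_v$, so $o,y\in K(v)$. By Lemma 4(c), $o\in K(v)$ implies $v\in D(o)$. Lemma 4(b), (6) and (8) give
$$\sum_{y,v}\mathbb P(0<\pi_{y,v}<1)\le\mathbb E\big[\#D(o)\,\#K(D(o))\big]\le C\chi\,\mathbb E[(\#D(o))^2]\le C\chi^5.$$

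Take $b=10\log\chi$. Together with (24), these estimates give $d\tilde\chi/dp\ge\tilde\chi^{2-o(1)}$ for almost every $p$ as $p\uparrow p_c$.

Fix $\varepsilon\in(0,1)$. Near $p_c$, the increasing function $-\tilde\chi^{-1+\varepsilon}$ has derivative at least $1-\varepsilon$ almost everywhere. Hence $\tilde\chi_p^{-1+\varepsilon}\ge(1-\varepsilon)(p_c-p)$. With Lemma 6, this proves
$$\chi_{p_c-\delta}=\delta^{-1+o(1)}.\tag{25}$$

With the parameters (12), Markov's inequality and (6) now give
$$\sup_{x\in V}\mathbb P_p(\#D(x)>k)\le C\chi_p/k\le\delta^{1-o(1)}.\tag{26}$$
Insert this in (13), with $m$ arbitrarily large. We obtain $\theta(p_c+\delta)=\delta^{1+o(1)}$, and in particular $\theta(p_c)=0$. Since $\mathrm{vol}\,\mathcal C(o)\le C\#D(o)$, the same bound and monotonicity give
$$\mathbb P_{p_c}(\mathrm{vol}\,\mathcal C(o)>n)\le n^{-1/2+o(1)}.$$

For the matching lower bound, take $p=p_c-n^{-1/2-\varepsilon}$. Clusters of volume at most $n$ contribute at most $n^{1/2+o(1)}=o(\chi_p)$ to the expected volume. By Hölder and (8),
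$$c\chi_p\le\mathbb E_p[\mathrm{vol}\,\mathcal C(o);\,\mathrm{vol}\,\mathcal C(o)>n]\le C_m\chi_p^2\,\mathbb P_{p_c}(\mathrm{vol}\,\mathcal C(o)>n)^{1-1/m}.$$
Use (25), and take $\varepsilon$ small and $m$ large. ∎

## 7. Above the critical point: proof of Theorem 1(a) and (b)

Use the parameters (12). Let $D_k(x)$ be the set revealed in the first $k$ steps of the exploration of $K(x)$. It contains $x$. Define two matrices on $V$:
$$\Psi(x,v)=\mathbb P_q(v\in D_k(x)),\qquad \Phi(x,v)=\mathbb P_q(v\in D_k(x),\ \#D(x)>k).$$
Both vanish when $d(x,v)>Ck$. This is because the examined boxes form a connected set, and each $N(u)$ is revealed outwards from $u$. In particular, $\Psi$ is bounded on $\ell^4(V)$.

**$\Phi$ is a contraction.** Let $\phi\ge0$ belong to $\ell^4(V)$. Change measure from $q$ to $p$ and apply Hölder with exponents $4,4,2$. By Lemma 6, (26) and (7),
$$\Phi\phi(x)\le\mathbb E_p\big[\varrho\,\mathbf 1\{\#D(x)>k\}\,\phi(D(x))\big]\le\delta^{1/4-o(1)}\big(\mathsf T_p[(\mathsf T_p\phi)^2](x)\big)^{1/2}.$$
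Take $\ell^4$ norms and use Theorem 10 and (25):
$$\|\Phi\|_{4\to4}\le\delta^{1/4-o(1)}\,\|\mathsf T_p\|_{2\to2}^{1/2}\,\|\mathsf T_p\|_{4\to4}\le\delta^{1/4-o(1)}.$$
Fix $\delta$ so small that $\|\Phi\|_{4\to4}\le1/2$. This determines $q>p_c$.

**Iteration.** For a finite set $\Lambda$, let $K^\Lambda(A)$ be the set of boxes met by paths in $(W\cup Z_A)\cap Q_\Lambda$ that start in $Z_A$. These sets increase to $K(A)$ as $\Lambda\uparrow V$. They satisfy Lemma 4(a) and (b), with the same proof.

Fix $y\in V$ and put $g(x)=\mathbb P_q(y\in K^\Lambda(x))$. If $\#D(x)\le k$, then $K^\Lambda(x)\subset D_k(x)$. Otherwise, use $K^\Lambda(x)\subset K^\Lambda(D_k(x))$ and condition on the first $k$ answers. This gives
$$g\le\Psi(\cdot,y)+\Phi g.$$
Moreover,
$$g(x)\le\mathbb P_q(Z_x\cap Q_\Lambda\ne\emptyset)\le\mathbb P_q\big(d(o,\eta^-)\ge d(o,x)-C_\Lambda\big).$$
So $g\in\ell^4(V)$ by (3), and $\Phi^ng\to0$. Iterating and then letting $\Lambda\uparrow V$, we obtain
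$$\tau_q(x,y)\le\sum_{n\ge0}(\Phi^n\Psi)(x,y)\qquad(x,y\in V).$$

Hence $\mathsf T_q$ is bounded on $\ell^4$. By symmetry and interpolation it is bounded on $\ell^2$. The $n$th term of the series is at most $C2^{-n}$, and it vanishes unless $d(x,y)\le Ck(n+1)$. So $\tau_q$ decays exponentially. With (2), this proves (b).

Finally, take any parameter in $(p_c,q]$. Since $G$ has unbounded orbits, it acts ergodically on the configuration. The number of unbounded clusters is therefore an almost sure constant $n\ge1$. If $n$ were finite, Cauchy–Schwarz would give
$$\sum_{x,y\in\Lambda}\tau(x,y)\ge\frac{\theta^2(\#\Lambda)^2}{n}$$
for every finite $\Lambda\subset V$. The left side is at most $\|\mathsf T_q\|\,\#\Lambda$, and $\theta>0$. This is a contradiction for large $\Lambda$, so $n=\infty$, proving (a). ∎

## 8. Proof of Corollary 2

If $h(M)>0$, then $p_c<p_u$ by Theorem 1. If $M$ is also simply connected and one-ended, [BDRS, Theorem 1.3] states that either $p_c=p_u>1/2$ or $p_u\le1-p_c$. Hence $p_c<1/2$.

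If $h(M)=0$, we use the Burton–Keane argument [BK]. The cells are almost surely compact [BDRS, Theorem B.1]. The expected number of cells meeting a box is still bounded, by the Mecke argument in Section 2. That argument needs only $\mathrm{vol}\,B(x,r+1)\le C\,\mathrm{vol}\,B(x,r)$ and $\mathrm{vol}\,B(x,r)\ge cr$ for $r\ge1$.

The number $n$ of unbounded clusters is almost surely constant. Recolouring white all cells that meet a large ball rules out $2\le n<\infty$.

Suppose $n=\infty$. The same recolouring gives radii $r<r'$ for which the following event has positive probability, the same for every $v\in V$: the cells meeting $B(v,r)$ are white and lie in $B(v,r')$, and deleting them splits their cluster into at least three unbounded components.

Let $\Lambda\subset V$ be finite, and let $\partial\Lambda$ be its boundary in the box graph. Choose at least $c\,\#\Lambda-C\,\#\partial\Lambda$ points of $\Lambda$ whose $r'$-balls are disjoint and lie inside $Q_\Lambda$. At each of these points where the event occurs, contract the corresponding connected set of cells. This produces trifurcation vertices in the adjacency graph of white cells.

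By the Burton–Keane counting lemma, their number is at most the number of cells meeting the boundary of $Q_\Lambda$. Taking expectations gives $\#\Lambda\le C\,\#\partial\Lambda$, which contradicts amenability. Thus $n\le1$ at every parameter, and $p_c=p_u$. ∎
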